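\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[left=3.2cm,right=3.2cm,top=4cm,bottom=4cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Ric}{Ric}
\allowdisplaybreaks

\begin{document}

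\title[The zeroth law for stochastic Navier--Stokes equations]{The zeroth law of turbulence for the stochastic Navier--Stokes equations on a closed 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the zeroth law of turbulence holds for a family of smooth ergodic stationary solutions to the incompressible Navier--Stokes equations on a closed three-dimensional Sol manifold. The only force is an additive white noise acting on finitely many modes and independent of the viscosity $\nu$. The mean dissipation equals the energy input $\eps$, while the mean energy is comparable to $\eps^{2/3}$ for all small $\nu$. The same equations have at least $c\eps^{1/4}\nu^{-3/4}$ distinct smooth ergodic stationary solutions, and the vanishing viscosity limit yields stationary dissipative measure-valued solutions to the stochastic Euler equations. The proof combines an exact finite-dimensional reduction with a Lyapunov function whose bounds are uniform in $\nu$.
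\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the randomly forced Navier--Stokes equations on a closed three-dimensional Riemannian manifold $M$,
\begin{equation}\label{ns}
\begin{aligned}
\dif u+\nabla_uu\,\dif t+\nabla P\,\dif t+\nu\cL u\,\dif t&=\dif W,\\
\Div u&=0.
\end{aligned}
\end{equation}
Here $u$ is the velocity, $P$ is the pressure, $\nu$ is the viscosity, and $W$ is a Wiener process which does not depend on $\nu$. The viscous operator is $\cL=-\Delta-\theta\Ric$, where $\Delta$ is the connection Laplacian and $\theta\in[-1,1]$ is fixed. The values $\theta=-1,0,1$ give the Hodge, Bochner and deformation Laplacians, which are the three operators in use; see \cite{CCD17}. For $\nu=0$, \eqref{ns} is the stochastic Euler system. We work with the following notions of solution.

\begin{definition}\label{d:sol}
Let $(\Omega,\mathcal F,(\mathcal F_t)_{t\in\R},\bP)$ be a stochastic basis carrying a two-sided Wiener process $W$ relative to $(\mathcal F_t)$. An adapted, divergence-free process $u$ with weakly continuous paths in $L^2$ is a \emph{solution} to \eqref{ns} if, almost surely,
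\begin{equation}\label{weak}
\la u(t)-u(s),\psi\ra=\int_s^t\big(\la u,\nabla_u\psi\ra-\nu\la u,\cL\psi\ra\big)\dif t'+\la W(t)-W(s),\psi\ra
\end{equation}
for all $s\le t$ and all smooth divergence-free $\psi$. A solution is called
\begin{enumerate}
\item \emph{smooth} if $u\in C(\R;C^\infty)$ almost surely;
\item \emph{stationary} if the law of $(u,W)$ is preserved by the shifts
\[
(u,W)\mapsto\big(u(\cdot+t),W(\cdot+t)-W(t)\big),\qquad t\in\R;
\]
\item \emph{ergodic} if it is stationary and every shift-invariant set of trajectories has probability $0$ or $1$.
\end{enumerate}
\end{definition}

Let $\eps=\frac12\E\|W(1)\|_{L^2}^2$ be the rate at which the noise supplies energy. By It\^o's formula, a smooth stationary solution of finite mean energy dissipates at exactly this rate, whatever the viscosity. The content of the zeroth law of turbulence \cite{Fri95} is therefore that this happens at bounded energy:
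\begin{equation}\label{zeroth}
\lim_{\nu\to0}\nu\E\|\nabla u^\nu\|_{L^2}^2=\eps>0,\qquad \limsup_{\nu\to0}\E\|u^\nu\|_{L^2}^2<\infty .
\end{equation}
On the flat torus, stationary solutions obeying the energy inequality were constructed by Flandoli and Gatarek \cite{FG95}, and this inequality bounds their energy by $O(\nu^{-1})$. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW19} showed that the improvement to $o(\nu^{-1})$, called weak anomalous dissipation, already implies Kolmogorov's $4/5$ law. They raised the existence of solutions with this property as an open problem.

Convex integration offers another route to stationary solutions. Hofmanov\'a, Zhu and Zhu \cite{HZZ22b} obtained infinitely many ergodic stationary solutions to the stochastic Euler and Navier--Stokes equations. L\"u and Zhu \cite{LZ24}, whose work is our starting point, constructed H\"older continuous stationary solutions to the stochastic Euler equations. The exponent was improved in \cite{KK24}, the Onsager range was reached for non-stationary solutions in \cite{LLZ25}, and the local energy inequality was obtained up to a stopping time in \cite{PT25}. A stationary Euler flow has to lose the energy that the noise supplies, but these constructions do not attribute the loss to viscosity. The Navier--Stokes solutions of \cite{HZZ22b} are not known to have finite dissipation. Accordingly, it is pointed out at the end of the introduction of \cite{HPZZ23} that one does not know whether the energy inequality restores unique ergodicity.

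For smooth deterministic flows, anomalous dissipation has been proved on finite time intervals \cite{BD23,BCCDS24,CP25} and for long time averages \cite{Che23}, using forces adapted to the viscosity. With a fixed white noise, the zeroth law or its weak form is known for simpler systems, such as the Burgers equation \cite{EKMS00}, a shell model \cite{FGV16} and passive scalars \cite{BBP22}.

This leaves two basic questions about \eqref{ns}.
\begin{enumerate}
\item[(i)] Can smooth stationary solutions, driven only by a fixed smooth additive noise, satisfy \eqref{zeroth}?
\item[(ii)] Does the energy balance single out one ergodic stationary solution?
\end{enumerate}
We show that on Sol manifolds the answer to (i) is yes and the answer to (ii) is no. To our knowledge, neither \eqref{zeroth} nor weak anomalous dissipation was previously known for the incompressible Navier--Stokes equations on any closed manifold when the only force is a fixed additive noise. We do not settle question (i) on the flat torus; see Remark~\ref{r:scope}.

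\subsection{Main results}\label{s:main}
Take a matrix in $\mathrm{SL}(2,\Z)$ with eigenvalues $e^{\pm L}$, $L>0$, and let $M$ be the mapping torus of the corresponding automorphism of $\mathbb T^2$. In coordinates $(x,y)$ which diagonalize the matrix, $M$ carries the metric and the global orthonormal frame
\begin{equation}\label{metric}
e^{2z}\dif x^2+e^{-2z}\dif y^2+\dif z^2,\qquad X=e^{-z}\partial_x,\quad Y=e^{z}\partial_y,\quad Z=\partial_z ,
\end{equation}
where $z\in\R/L\Z$; see Appendix~\ref{s:geo}. We normalize the volume measure to have mass one. Let $\K=(2\pi/L)\Z$ and put
\[
e_0=1,\qquad e_j=\sqrt2\cos jz,\quad e_{-j}=\sqrt2\sin jz\qquad(0<j\in\K).
\]
Throughout the paper the noise is
\begin{equation}\label{noise}
W=\sum_{j\in J}\sigma_j\beta_j\,e_jX,\qquad \sigma_j=\sigma_{-j}>0,\qquad \eps=\frac12\sum_{j\in J}\sigma_j^2,
\end{equation}
where $J=-J\subset\K$ is a finite set with at least three elements and the $\beta_j$ are independent Brownian motions. The fields $e_jX$ are divergence-free eigenfields of $\cL$. Constants depend only on $L$, $J$ and the ratios $\sigma_j^2/\eps$, and on the order $p$ of a moment when one is present.

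The first theorem answers (i).

\begin{theorem}\label{t:1}
There is $c>0$ such that for every $0<\nu\le c\eps^{1/3}$ the system \eqref{ns} has a smooth ergodic stationary solution $u^\nu$ with
\[
\nu\E\la\cL u^\nu,u^\nu\ra=\eps,\qquad \E\|u^\nu\|_{L^2}^2\ge c\eps^{2/3},\qquad \E\|u^\nu\|_{L^\infty}^p\le C_p\,\eps^{p/3}\quad(1\le p<\infty).
\]
In particular, the zeroth law \eqref{zeroth} holds.
\end{theorem}

Thus the dissipation is comparable to the cube of the root mean square velocity, as Taylor and Kolmogorov predicted. No stationary solution has energy of smaller order; see Lemma~\ref{l:lower}.

These solutions belong to a larger family, which answers (ii). We call a vector field \emph{layered} if it has the form $a(z)X+b(z)Y+UZ$ with $U\in\R$. Let $H_J=\operatorname{span}\{e_j:j\in J\}$, and for $0<k\in\K$ set
\[
E_k=\big\{aX+bY+UZ:\ a\in H_J,\ 0\ne b\in\operatorname{span}\{e_k,e_{-k}\},\ U\in\R\big\}.
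\]
We also write
\[
\gamma_j=\nu(1+j^2)\quad(j\in\K),\qquad \kappa=2(1+\theta)\in[0,4].
\]

\begin{theorem}\label{t:2}
There is $\eta_0>0$ such that the following holds for every $\nu>0$.
\begin{enumerate}
\item Let $0<k\in\K$ satisfy $\kappa\nu\gamma_k^2\le\eta_0\eps$. Then \eqref{ns} has a stationary solution $u^{\nu,k}$ with values in $E_k$, unique in law. It is smooth and ergodic, $\nu\E\la\cL u^{\nu,k},u^{\nu,k}\ra=\eps$, and
\begin{equation}\label{twosided}
\E\|u^{\nu,k}\|_{L^2}^2\ge c\Big(\gamma_k^2+\frac{\eps}{\gamma_k}\Big),\qquad
\E\|u^{\nu,k}\|_{L^\infty}^{2p}\le C_p\Big(\gamma_k^2+\frac{\eps}{\gamma_k}\Big)^p\quad(1\le p<\infty).
\end{equation}
Moreover, every initial datum in $E_k$ gives rise to a global smooth solution $u$, and almost surely, as $T\to\infty$,
\begin{equation}\label{timeav}
\frac1T\int_0^T\|u\|_{L^2}^2\dif t\to\E\|u^{\nu,k}\|_{L^2}^2,\qquad \frac\nu T\int_0^T\la\cL u,u\ra\dif t\to\eps .
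\end{equation}
\item If $\kappa\nu\gamma_k^2\ge\eps$, there is no stationary solution with values in $E_k$.
\item Every layered ergodic stationary solution either takes values in one of the sets $E_k$, or has a component $b$ which is independent of $z$.
\end{enumerate}
\end{theorem}

There is thus an ergodic state for each wavenumber up to a constant multiple of the Kolmogorov wavenumber $(\eps/\nu^3)^{1/4}$, and for each wavenumber without restriction if $\theta=-1$. By \eqref{twosided}, weak anomalous dissipation holds throughout the range $1\ll k\ll\nu^{-3/4}$. The energy stays bounded exactly when $k$ is comparable to the Taylor wavenumber $\nu^{-1/2}$.

The last theorem returns to the stochastic Euler equations.

\begin{theorem}\label{t:3}
Fix $\gamma>0$ and choose $k=k(\nu)$ with $\gamma_k\to\gamma$ as $\nu\to0$. Then $u^{\nu,k}$ converges in law in $C(\R;H^{-1})$ to a process $v$. There is a positive process $r$ such that $(v,r,W)$ is stationary and ergodic, $\Div v=0$, and
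\begin{gather}
\dif v+\Div\big(v\otimes v+r^2\,Y\otimes Y\big)\dif t+\nabla P\,\dif t=\dif W,\label{euler}\\
\tfrac12\dif\big(\|v\|_{L^2}^2+r^2\big)=(\eps-\gamma r^2)\dif t+\la v,\dif W\ra,\qquad \gamma\E r^2=\eps .\label{eulerenergy}
\end{gather}
\end{theorem}

The limit is a dissipative measure-valued solution of the kind studied in \cite{HZZ22a}. Its dissipation rate $\gamma r^2$ is the limit of the viscous one.

\begin{remark}[Scope]\label{r:scope}
The proof depends on the geometry of $M$ and on the noise being parallel to $X$. It does not cover the flat torus or a noise acting on all modes. The solutions in Theorem~\ref{t:1} are unstable, since by \eqref{modes} an infinitesimal perturbation of $b$ at a wavenumber $k'<k$ grows at the mean rate $\gamma_k-\gamma_{k'}$. Some selection cannot be avoided for this noise, because \eqref{twosided} with $k$ fixed gives stationary solutions with energy of order $\nu^{-1}$. Finally, the energy flux is constant across the intermediate scales (Corollary~\ref{c:flux}), but energy passes directly from the large scales to the wavenumber $k$. There is no Kolmogorov spectrum, and the convergence in Theorem~\ref{t:3} is only weak.
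\end{remark}

\begin{remark}[Idea of the proof and its sources]\label{r:idea}
The manifold $M$ is the setting of the fast dynamo of Arnold, Zeldovich, Ruzmaikin and Sokolov \cite{AZRS81}, in which the flow of $Z$ stretches a magnetic field at a rate that survives small resistivity. We use this stretching for the velocity itself. The mean flow $UZ$ amplifies $b$ at rate $U$ at every wavenumber, and viscosity damps it at rate $\gamma_k$. Stationarity then forces $\E U=\gamma_k$, and the energy travels along the chain $a\to U\to b$.

The analytic problem is to bound $a$ and $U$, whose damping vanishes with $\nu$, and to keep $b$ away from the invariant set $\{b=0\}$. Partially damped quadratic SDEs are studied in \cite{FGH21,BL24}, and stationary measures off an invariant subspace in \cite{Ben18,CH21,BBP25}. The Lorenz systems of \cite{FGH21,CH21} and the three-variable model of \cite{MP14} are close relatives of our reduced equations. We treat both difficulties with one explicit function, the energy plus two logarithms as in Volterra's first integral. We add to it a cross term of the kind familiar from hypocoercivity \cite{Vil09}.
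\end{remark}

\subsection*{Organization of the paper}
Section~\ref{s:pre} fixes notation and lists the facts about diffusions that we need. In Section~\ref{s:red} we reduce \eqref{ns} to an SDE, state the key Proposition~\ref{p:main}, and deduce Theorems~\ref{t:1} and~\ref{t:2} from it. The Lyapunov function is built in Section~\ref{s:lyap}, and Proposition~\ref{p:main} is proved in Section~\ref{s:erg}. Section~\ref{s:euler} contains the proof of Theorem~\ref{t:3}. The geometric computations are collected in Appendix~\ref{s:geo}.

\section{Preliminaries}\label{s:pre}

We write $f\lesssim g$ for $f\le Cg$, with $C$ as in Section~\ref{s:main}, and $f\asymp g$ when both $f\lesssim g$ and $g\lesssim f$. The positive and negative parts of a real number $w$ are $w_\pm\ge0$. We set
\[
N=\#J\ge3,\qquad k_0=\max J,\qquad q_j=\frac{\sigma_j^2}{2\eps},\qquad q_*=\min_{j\in J}q_j ,
\]
so that $\sum_jq_j=1$.

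\subsection{Function spaces}
The inner product of $L^2(M)$ is $\la\cdot,\cdot\ra$, and $\|u\|_{H^{-1}}=\|(1+\cL)^{-1/2}u\|_{L^2}$. Spaces of continuous paths on $\R$ carry the topology of locally uniform convergence. For a function $f$ of $z$ alone we write $f'=\partial_zf$, $\|f\|=\|f\|_{L^2}$ and $f_j=\la f,e_j\ra$. The functions $e_j$ are orthonormal. On $H_J$ the derivative $\partial_z$ generates rotations of the planes $(f_j,f_{-j})$.

\subsection{Probabilistic elements}\label{s:prob}
Consider an SDE on an open set $\cX\subset\R^n$ with a smooth drift and constant noise vector fields. Let $\cG$ be its generator and $P_\tau$ its transition semigroup. We use three standard facts.
\begin{enumerate}
\item[(P1)] If $\Lambda\in C^2(\cX)$ has compact sublevel sets and $\cG\Lambda$ is bounded above, then solutions stay in $\cX$ for all positive times \cite[Chapter 3]{Kha12}.
\item[(P2)] Suppose that solutions are global, and that the noise fields, together with their iterated Lie brackets with one another and with the drift, span $\R^n$ at every point. Then $P_\tau f$ is continuous for all $\tau>0$ and all bounded Borel $f$. This strong Feller property follows from H\"ormander's theorem; see \cite{IK74}.
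\item[(P3)] For a Feller semigroup, each weak limit point of $T^{-1}\int_0^TP_\tau(\xi,\cdot)\dif\tau$ as $T\to\infty$ is invariant. If the invariant probability measure is unique, the associated stationary process is ergodic \cite[Chapter 3]{DZ96}.
\end{enumerate}
We also recall that if a finite signed measure is invariant under a Markov kernel, then so are its positive and negative parts.

\section{Reduction to a finite-dimensional diffusion and results}\label{s:red}

\subsection{Layered solutions and the main proposition}
By Lemma~\ref{l:geo}, a smooth layered field $u=aX+bY+UZ$ is divergence-free and satisfies
\begin{equation}\label{formulas}
\begin{aligned}
\nabla_uu&=U(a'+a)X+U(b'-b)Y+(b^2-a^2)Z,\\
\cL u&=(a-a'')X+(b-b'')Y+\kappa UZ .
\end{aligned}
\end{equation}
Let $P=P(z)$ be a periodic function with $P'=a^2-b^2-\|a\|^2+\|b\|^2$. With this pressure, $u$ solves \eqref{ns} provided that
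\begin{equation}\label{layered}
\begin{aligned}
\dif a&=\big(-U(a'+a)-\nu(a-a'')\big)\dif t+\sum_{j\in J}\sigma_je_j\,\dif\beta_j,\\
\dif b&=\big(-U(b'-b)-\nu(b-b'')\big)\dif t,\\
\dif U&=\big(\|a\|^2-\|b\|^2-\kappa\nu U\big)\dif t .
\end{aligned}
\end{equation}
Conversely, testing \eqref{weak} with $e_jX$, $e_jY$ and $Z$ shows that every layered solution satisfies \eqref{layered} mode by mode.

The closure of $E_k$ is a finite-dimensional vector space of smooth fields. On this space \eqref{layered} is an SDE with polynomial drift, and It\^o's formula gives
\begin{equation}\label{energy}
\tfrac12\dif\|u\|_{L^2}^2=\big(\eps-\nu\la\cL u,u\ra\big)\dif t+\la u,\dif W\ra,
\end{equation}
where
\begin{equation}\label{diss}
\nu\la\cL u,u\ra=\sum_{j\in J}\gamma_ja_j^2+\gamma_k\|b\|^2+\kappa\nu U^2\ge0 .
\end{equation}
Its solutions are therefore global and pathwise unique. On $E_k$ we write $b=\sqrt2\,r\cos(kz-\phi)$ with $r>0$ and $\phi\in\R/2\pi\Z$. With $\gamma=\gamma_k$, the system becomes
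\begin{equation}\label{sde}
\begin{aligned}
\dif a&=\big(-U(a'+a)-\nu(a-a'')\big)\dif t+\sum_{j\in J}\sigma_je_j\,\dif\beta_j,\\
\dif r&=(U-\gamma)r\,\dif t,\\
\dif U&=\big(\|a\|^2-r^2-\kappa\nu U\big)\dif t,
\end{aligned}
\end{equation}
together with $\dif\phi=kU\dif t$. In particular $E_k$ is invariant. We shall study \eqref{sde} for all $\gamma>0$ and $0\le\nu\le\gamma$, which includes the inviscid limit.

To remove the dimensional parameters, put
\begin{equation}\label{par}
m=\frac\eps\gamma,\qquad\mu=\frac{\gamma}{\sqrt m},\qquad\rho=\frac{\kappa\nu}\gamma,\qquad\eta=\rho\mu^2=\frac{\kappa\nu\gamma^2}{\eps},\qquad\delta_j=\frac{\nu(1+j^2)}\gamma ,
\end{equation}
and change variables by
\begin{equation}\label{scale}
\tau=\sqrt m\,t,\qquad a=\sqrt m\,\alpha,\qquad r=\sqrt m\,e^{\ell},\qquad U=\gamma+\sqrt m\,V .
\end{equation}
Since $\sigma_j^2m^{-3/2}=2\mu q_j$, we obtain, with new independent Brownian motions $\tilde\beta_j$,
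\begin{equation}\label{norm}
\begin{aligned}
\dif\alpha_j&=-\big((V+\mu)(\alpha'+\alpha)_j+\mu\delta_j\alpha_j\big)\dif\tau+\sqrt{2\mu q_j}\,\dif\tilde\beta_j,\qquad j\in J,\\
\dif\ell&=V\dif\tau,\\
\dif V&=\big(\|\alpha\|^2-e^{2\ell}-\eta-\rho\mu V\big)\dif\tau .
\end{aligned}
\end{equation}
We regard this as an equation for $\xi=(\alpha,\ell,V)$ in $\cX=(H_J\setminus\{0\})\times\R^2$. The following proposition is the core of the paper. Its proof occupies Sections~\ref{s:lyap} and~\ref{s:erg}.

\begin{proposition}\label{p:main}
There is $\eta_0\in(0,\frac12]$ with the following property. Let $\mu>0$, $\rho\ge0$ and $0\le\delta_j\le1+k_0^2$, and assume that $\eta=\rho\mu^2\le\eta_0$.
\begin{enumerate}
\item Solutions to \eqref{norm} stay in $\cX$ for all positive times.
\item There is an invariant probability measure $\pi$. For each $T>0$ it is the only invariant probability measure of the kernel $P_T$.
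\item For every integer $p\ge1$,
\begin{equation}\label{moments}
\int_{\cX}\Big(\|\alpha\|^2+\big|\log\|\alpha\|\big|+e^{2\ell}+|\ell|+V^2\Big)^p\dif\pi\le C_p(1+\mu)^{2p},
\end{equation}
where $C_p$ does not depend on $\mu$, $\rho$ or the $\delta_j$.
\item For every initial point and every continuous $f\in L^1(\pi)$, almost surely
\[
\frac1T\int_0^Tf(\xi(\tau))\dif\tau\to\int_{\cX}f\dif\pi\qquad\text{as }T\to\infty .
\]
\end{enumerate}
\end{proposition}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{t:2}]
\emph{Existence and uniqueness.} Let $\gamma=\gamma_k$. By \eqref{par}, the hypothesis of part (1) says that $\eta\le\eta_0$, so Proposition~\ref{p:main} applies.

Each $a_j$, $j\in J$, is a continuous semimartingale with quadratic variation $\sigma_j^2t$. By the occupation time formula, the set of times at which it vanishes has measure zero. Hence a stationary solution in $E_k$ has $a(t)\ne0$ almost surely for each $t$. By pathwise uniqueness, laws of stationary solutions in $E_k$ then correspond bijectively to invariant probability measures of the Markov process $(\xi,\phi)$.

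Replace $\phi$ by $\varphi=\phi-k\ell$. Then $\dif\varphi=k\mu\,\dif\tau$, so $\varphi$ rotates at a deterministic nonzero speed. The product of $\pi$ and the uniform measure on the circle is therefore invariant. Let $\varpi$ be any invariant probability measure, and define complex measures on $\cX$ by
\[
\varpi_n(\dif\xi)=\int e^{in\varphi}\varpi(\dif\xi,\dif\varphi),\qquad n\in\Z .
\]
Invariance gives $e^{ink\mu\tau}\varpi_nP_\tau=\varpi_n$ for all $\tau\ge0$. Taking $\tau$ equal to the period of the rotation and using Proposition~\ref{p:main}(2), we find $\varpi_n=c_n\pi$. Taking general $\tau$ then gives $c_n=0$ for $n\ne0$. So the invariant measure is unique.

By (P3), the corresponding two-sided stationary process $u=u^{\nu,k}$ is ergodic. Equation \eqref{weak} expresses $W$ in terms of the path of $u$, so the pair $(u,W)$ is ergodic too.

\emph{Bounds.} On $E_k$ we have, with a constant independent of $k$,
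\[
\|u\|_{L^\infty}^2\lesssim\|u\|_{L^2}^2=m\big(\|\alpha\|^2+e^{2\ell}\big)+(\gamma+\sqrt m\,V)^2 .
\]
Since $m(1+\mu)^2\le2(m+\gamma^2)$, the upper bound in \eqref{twosided} follows from \eqref{moments}. We may now take expectations in \eqref{energy}, which gives $\nu\E\la\cL u,u\ra=\eps$.

By \eqref{diss} and $\nu\le\gamma$, this identity implies $\eps\lesssim\gamma\E\|u\|_{L^2}^2$. Also, $\ell$ is integrable and stationary, so $\E V=0$. Hence $\E\|u\|_{L^2}^2\ge(\E U)^2=\gamma^2$. These two inequalities prove the lower bound in \eqref{twosided}.

The energy and the dissipation are continuous $\pi$-integrable functions of $\xi$. Thus \eqref{timeav} follows from Proposition~\ref{p:main}(4) when $a(0)\ne0$. When $a(0)=0$, we first apply the Markov property at a time at which $a\ne0$ almost surely. This proves part (1).

\emph{Proof of part (2).} Here $\kappa>0$, so the quadratic form \eqref{diss} is positive definite. By \eqref{energy}, the mean energy of a solution with a deterministic initial datum is eventually bounded by a constant independent of that datum. A stationary solution in $E_k$ therefore has finite mean energy, and its mean dissipation is $\eps$. As $b\neq0$, we get $\kappa\nu\E U^2<\eps$. On the other hand, by stationarity,
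\[
\frac1t\int_0^t(U-\gamma_k)\dif s=\frac{\log r(t)-\log r(0)}t\longrightarrow0\quad\text{in probability}.
\]
The $L^1$ ergodic theorem gives $\E U=\gamma_k$. Hence $\kappa\nu\gamma_k^2<\eps$, contrary to the assumption.

\emph{Proof of part (3).} Let $\hat a_j,\hat b_j$ be the complex Fourier coefficients of a layered stationary solution. By \eqref{layered},
\begin{equation}\label{modes}
\begin{aligned}
|\hat b_j(t)|&=|\hat b_j(0)|\exp\Big(\int_0^tU\dif s-\gamma_jt\Big),&&j\in\K,\\
|\hat a_j(t)|&=|\hat a_j(0)|\exp\Big(-\int_0^tU\dif s-\gamma_jt\Big),&&j\in\K\setminus J .
\end{aligned}
\end{equation}
The events $\{\hat b_j\ne0\}$ are shift invariant, so by ergodicity they have probability $0$ or $1$. Unless $b=0$, there is a smallest $k\ge0$ with $\hat b_k\ne0$ almost surely. Consider the finite stationary processes $|\hat b_j|/|\hat b_k|$ for $j>k$, and $|\hat a_j||\hat b_k|$ for $j\notin J$. By \eqref{modes}, each decays at a deterministic exponential rate, and so vanishes. If $k=0$, then $b$ is independent of $z$. If $k>0$, the solution lies in $E_k$.
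\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:1}]
Let $k$ be the smallest positive element of $\K$ with $\gamma_k\ge\eps^{1/3}$. If $\nu\eps^{-1/3}$ is small enough, then
\[
\gamma_k\le2\eps^{1/3},\qquad \kappa\nu\gamma_k^2/\eps\le16\nu\eps^{-1/3}\le\eta_0 .
\]
We take $u^\nu=u^{\nu,k}$ and apply Theorem~\ref{t:2}(1), noting that $\gamma_k^2+\eps/\gamma_k\asymp\eps^{2/3}$. By Lemma~\ref{l:geo},
\[
\nu\E\|\nabla u^\nu\|_{L^2}^2=\eps-2\theta\nu\E U^2=\eps+O(\nu\eps^{2/3}),
\]
which gives \eqref{zeroth}.
\end{proof}

The next lemma shows that the energy in Theorem~\ref{t:1} has the least possible order. It requires neither symmetry nor smoothness.

\begin{lemma}\label{l:lower}
If $0\le\nu\le\eps^{1/3}$, every stationary solution to \eqref{ns} satisfies $\E\|u\|_{L^2}^2\gtrsim\eps^{2/3}$.
\end{lemma}

\begin{proof}
We may assume that $K=\E\|u\|_{L^2}^2$ is finite. Use \eqref{weak} with $\psi=e_jX$ for some $j\in J$, with $s=0$ and $t=\eps^{-1/3}$. This yields
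\[
\eps^{1/3}\asymp\sigma_j\E|\beta_j(t)|\lesssim(1+\nu t)K^{1/2}+tK\lesssim K^{1/2}+\eps^{-1/3}K,
\]
and the claim follows.
\end{proof}

On a manifold, the natural substitute for the $4/5$ law is the constancy of the spectral energy flux. Let $\Pi_\lambda$ be the spectral projection of $\cL$ onto the eigenvalues not exceeding $\lambda$.

\begin{corollary}\label{c:flux}
Let $u=u^\nu$ and $k$ be as in the proof of Theorem~\ref{t:1}. For $4+k_0^2\le\lambda<1+k^2$, the mean flux does not depend on $\lambda$, and
\[
\E\la\nabla_uu,\Pi_\lambda u\ra=\eps+O(\nu\eps^{2/3}).
\]
\end{corollary}

\begin{proof}
For these $\lambda$ we have $\Pi_\lambda u=aX+UZ$, so $\la\nabla_uu,\Pi_\lambda u\ra=Ur^2$ by \eqref{formulas}. Stationarity of $r^2$ gives $\E[Ur^2]=\gamma_k\E r^2$. By \eqref{diss}, this equals $\eps-O(\nu\E\|u\|_{L^2}^2)$.
\end{proof}

\section{Construction of the Lyapunov function}\label{s:lyap}

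In this section $\mu>0$, $\rho\ge0$, $0\le\delta_j\le1+k_0^2$ and $\eta=\rho\mu^2\le\frac12$. No constant depends on these parameters. We put $\bar\mu=1+\mu$ and
\[
A=\|\alpha\|^2,\qquad B=e^{2\ell},\qquad R=q_*\sum_{j\in J}\frac{\alpha_j^2}{q_j},\qquad S=A+\frac1R+\rho V^2 .
\]
Then $q_*A\le R\le A$ and $S\ge A+A^{-1}\ge2$. The generator of \eqref{norm} is
\[
\cG=\sum_{j\in J}\Big(\mu q_j\partial_j^2-\big((V+\mu)(\alpha'+\alpha)_j+\mu\delta_j\alpha_j\big)\partial_j\Big)+V\partial_\ell+(A-B-\eta-\rho\mu V)\partial_V ,
\]
where $\partial_j=\partial/\partial\alpha_j$. With $\Gamma(f,g)=\mu\sum_jq_j\partial_jf\,\partial_jg$ and $\Gamma(f)=\Gamma(f,f)$, we have
\[
\cG(fg)=f\cG g+g\cG f+2\Gamma(f,g),\qquad \cG F(f)=F'(f)\cG f+F''(f)\Gamma(f).
\]

\subsection{The logarithmic energy}
The rotations generated by $\partial_z$ preserve $A$. They also preserve $R$, because $q_j=q_{-j}$. Hence
\begin{equation}\label{GA}
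\cG A=2\mu-2(V+\mu+\mu\delta)A,\qquad \cG R=2\mu Nq_*-2(V+\mu+\mu\tilde\delta)R,
\end{equation}
where $\delta=\delta(\alpha)$ and $\tilde\delta=\tilde\delta(\alpha)$ are convex combinations of the $\delta_j$. Moreover, $\Gamma(A)\le4\mu A$ and $\Gamma(R)=4\mu q_*R$. Setting $h=(N-2)q_*$, we obtain
\begin{equation}\label{GlogR}
\cG\log R=-2V-2\mu(1+\tilde\delta)+\frac{2\mu h}R,\qquad \Gamma(\log R)\le\frac{4\mu}R .
\end{equation}
The assumption $N\ge3$ ensures that $0<h<1$. We define
\begin{equation}\label{Lambda}
\Lambda=1+\tfrac12\big(A-\log R+B+V^2\big)-(1-\eta)\ell .
\end{equation}
The coefficients are chosen so that all terms linear in $V$ cancel in $\cG\Lambda$.

\begin{lemma}\label{l:Lambda}
We have $\Lambda\ge1$ and
\begin{equation}\label{equiv}
\Lambda\asymp1+A+|\log R|+B+|\ell|+V^2 .
\end{equation}
With $C_0=3+k_0^2$,
\begin{equation}\label{GLambda}
\cG\Lambda\le\mu(C_0-hS),\qquad |\cG\Lambda|+\Gamma(\Lambda)\lesssim\mu S .
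\end{equation}
\end{lemma}

\begin{proof}
If $R\le1$, then $A-\log R=A+|\log R|$. If $R>1$, then $0<\log R\le\log A\le A/2$. Similarly, $\frac12B-(1-\eta)\ell\ge\frac12(B+|\ell|)$ if $\ell\le0$, while $\ell\le B/4$ if $\ell>0$. This proves $\Lambda\ge1$ and \eqref{equiv}.

By \eqref{GA} and \eqref{GlogR},
\begin{align*}
\cG\Lambda&=\mu-(V+\mu+\mu\delta)A+V+\mu(1+\tilde\delta)-\frac{\mu h}R\\
&\qquad+VB+V(A-B-\eta-\rho\mu V)-(1-\eta)V\\
&=\mu\Big(2+\tilde\delta-(1+\delta)A-\frac hR-\rho V^2\Big).
\end{align*}
Also, $\Gamma(\Lambda)\le\frac12\Gamma(A)+\frac12\Gamma(\log R)\le2\mu S$. These formulas give \eqref{GLambda}.
\end{proof}

\subsection{The corrector}
Estimate \eqref{GLambda} gives a negative drift when $A$ is very large or very small. Since $\rho$ may vanish, it gives no control of $\ell$ and $V$. To obtain such control we introduce
\[
w=\log R+\ell=\log\big(R\sqrt B\big),\qquad \Psi=Vw .
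\]
By \eqref{equiv},
\begin{equation}\label{sizes}
|V|+\sqrt B+w_+\lesssim\Lambda^{1/2},\qquad |w|\lesssim\Lambda,\qquad|\Psi|\lesssim\Lambda^{3/2}.
\end{equation}
For the bound on $w_+$ we used $R\sqrt B\lesssim\Lambda^{3/2}$.

\begin{lemma}\label{l:Psi}
There are $c_1,C_1>0$ such that
\[
\cG\Psi\le-c_1\frac\Lambda S+C_1\sqrt\eta\,S\Lambda+C_1\bar\mu S\Lambda^{1/2}.
\]
\end{lemma}

\begin{proof}
Since $\Gamma(V,w)=0$, formula \eqref{GlogR} gives
\begin{equation}\label{GPsi}
\cG\Psi=-V^2+(A-B)w+2\mu V\Big(\frac hR-1-\tilde\delta\Big)-(\eta+\rho\mu V)w .
\end{equation}
The third term is $O(\mu S\Lambda^{1/2})$. As $\rho\mu|V|=\sqrt{\eta\rho V^2}\le\sqrt{\eta S}$, the fourth term is $O(\sqrt\eta\,S\Lambda)$.

For the second term, write
\[
(A-B)w=-Aw_--Bw_++Aw_++Bw_- .
\]
By \eqref{sizes}, $Aw_+\lesssim S\Lambda^{1/2}$. The inequality $w_-\le e^{-w}$ gives $Bw_-\le\sqrt B/R\lesssim S\Lambda^{1/2}$. Thus
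\[
\cG\Psi\le-\big(V^2+Aw_-+Bw_+\big)+C\sqrt\eta\,S\Lambda+C\bar\mu S\Lambda^{1/2},
\]
and it remains to prove that
\begin{equation}\label{coerc}
\frac\Lambda S\lesssim V^2+Aw_-+Bw_++S\Lambda^{1/2}.
\end{equation}
We go through the terms in \eqref{equiv}, recalling that $S\ge1$. The term $V^2$ needs no argument, and $1+A+|\log R|\lesssim S$. Next, $|\ell|\le w_-+w_++|\log R|$, where $w_+\lesssim\Lambda^{1/2}$ and
\[
w_-/S\le Rw_-\le Aw_- .
\]
Finally, if $w\ge1$, then $B\le Bw_+$. If $w<1$, then $\sqrt B\le e/R$, so that $B\le e\sqrt B/R\lesssim S\Lambda^{1/2}$. This proves \eqref{coerc}.
\end{proof}

\subsection{Choice of parameters and the drift inequality}
The two lemmas complement each other: the first is effective where $S$ is large, and the second where $S$ is bounded. We fix
\begin{equation}\label{choice}
K=\frac{C_0^2}{hc_1},\qquad \eta_0=\min\Big\{\frac12,\Big(\frac h{4KC_1}\Big)^2\Big\}.
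\end{equation}

\begin{lemma}\label{l:drift}
Let $\eta\le\eta_0$ and let $p\ge1$ be an integer. There is a constant $D_p$ such that the function
\[
\Phi=\frac{\Lambda^{p+1}}{p+1}+K\mu\Lambda^{p-1}\Psi+D_p\bar\mu^{2p}\Lambda
\]
is nonnegative and satisfies
\begin{equation}\label{drift}
\cG\Phi\le\mu\Big(-\frac h2\Lambda^p+C_0D_p\bar\mu^{2p}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi_0$ be the sum of the first two terms of $\Phi$. By Lemma~\ref{l:Lambda},
\[
\cG\frac{\Lambda^{p+1}}{p+1}=\Lambda^p\cG\Lambda+p\Lambda^{p-1}\Gamma(\Lambda)\le\mu\Lambda^p(C_0-hS)+C_p\mu S\Lambda^{p-1}.
\]
The same lemma gives $|\cG\Lambda^{p-1}|\le C_p\mu S\Lambda^{p-2}$. By the Cauchy--Schwarz inequality and \eqref{GlogR},
\[
|\Gamma(\Lambda,\Psi)|=|V|\,|\Gamma(\Lambda,\log R)|\lesssim\mu S\Lambda^{1/2}.
\]
Together with \eqref{sizes}, these bounds yield
\[
\cG(\Lambda^{p-1}\Psi)\le\Lambda^{p-1}\cG\Psi+C_p\mu S\Lambda^{p-1/2}.
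\]
We now insert Lemma~\ref{l:Psi} and obtain
\[
\cG\Phi_0\le\mu\Lambda^p\Big(C_0-hS-\frac{Kc_1}S+KC_1\sqrt\eta\,S\Big)+C_p\mu\bar\mu S\Lambda^{p-1/2}.
\]
By \eqref{choice} and Young's inequality,
\[
\frac{hS}4+\frac{Kc_1}S\ge\sqrt{hKc_1}=C_0,\qquad KC_1\sqrt\eta\le\frac h4,\qquad C_p\bar\mu\Lambda^{p-1/2}\le\frac h4\Lambda^p+C_p'\bar\mu^{2p}.
\]
Consequently,
\[
\cG\Phi_0\le\mu S\Big(-\frac h4\Lambda^p+C_p'\bar\mu^{2p}\Big).
\]
If $D_p\ge C_p'/h$, adding $D_p\bar\mu^{2p}\cG\Lambda\le\mu D_p\bar\mu^{2p}(C_0-hS)$ and using $S\ge2$ gives \eqref{drift}.

Finally, by \eqref{sizes} and Young's inequality,
\[
K\mu\Lambda^{p-1}|\Psi|\le C\bar\mu\Lambda^{p+1/2}\le\frac{\Lambda^{p+1}}{p+1}+C_p''\bar\mu^{2p}\Lambda .
\]
Hence $\Phi\ge0$ if we also take $D_p\ge C_p''$.
\end{proof}

\section{Ergodicity and proof of Proposition~\ref{p:main}}\label{s:erg}

Let $\eta_0$ be given by \eqref{choice}. By Lemma~\ref{l:Lambda}, the sublevel sets of $\Lambda$ are compact in $\cX$ and $\cG\Lambda\le C_0\mu$. Part (1) of the proposition follows from (P1).

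\subsection{The strong Feller property}
Let $F$ be the drift in \eqref{norm}. The noise fields are nonzero multiples of the $\partial_j$, $j\in J$. We compute
\[
[\partial_j,[\partial_j,F]]=2\partial_V,\qquad[\partial_V,F]=\partial_\ell-\rho\mu\,\partial_V-\sum_{j\in J}(\alpha'+\alpha)_j\partial_j .
\]
Together with the $\partial_j$, these fields span the tangent space at every point. By (P2), $P_\tau$ is strong Feller for each $\tau>0$.

\subsection{Existence and moment estimates}
Fix an initial point $\xi\in\cX$. Apply It\^o's formula to $\Phi$ up to the exit times from the sublevel sets of $\Lambda$, and let these times tend to infinity. Lemma~\ref{l:drift} gives
\begin{equation}\label{average}
\frac1T\int_0^T\E\Lambda^p(\xi(\tau))\dif\tau\le\frac{2\Phi(\xi)}{h\mu T}+\frac{2C_0D_p}h\bar\mu^{2p}.
\end{equation}
So the measures $T^{-1}\int_0^TP_\tau(\xi,\cdot)\dif\tau$, $T\ge1$, are tight on $\cX$. By (P3), any limit point $\pi$ as $T\to\infty$ is invariant. By lower semicontinuity, $\int\Lambda^p\dif\pi\le C_p\bar\mu^{2p}$ for all $p$. In view of \eqref{equiv} and $R\asymp A$, this is \eqref{moments}.

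\subsection{Uniqueness}
Fix $\alpha_*\in H_J$ with $\|\alpha_*\|^2=1+\eta$, and let $\xi_*=(\alpha_*,0,0)$.

\begin{lemma}\label{l:access}
For every $\xi\in\cX$ and every neighborhood $O$ of $\xi_*$, we have $P_\tau(\xi,O)>0$ for all sufficiently large $\tau$.
\end{lemma}

\begin{proof}
Write $\xi=(\alpha^0,\ell^0,V^0)$. Choose a smooth path $n(\tau)$ in the unit sphere of $H_J$ which starts at $\alpha^0/\|\alpha^0\|$ and equals $\alpha_*/\|\alpha_*\|$ for $\tau\ge1$. Choose a smooth $\chi:[0,\infty)\to[0,1]$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. Insert
\[
\alpha(\tau)=\Big(\chi(\tau)\|\alpha^0\|^2+(1-\chi(\tau))\big(\eta+e^{-V(\tau)}\big)\Big)^{1/2}n(\tau)
\]
into the last two equations of \eqref{norm}, and solve the resulting ODE from $(\ell^0,V^0)$. The coercive function $H=\frac12V^2+\frac12e^{2\ell}-\ell$ satisfies
\[
\frac{\dif H}{\dif\tau}=\chi V\big(\|\alpha^0\|^2-\eta-1\big)+(1-\chi)V\big(e^{-V}-1\big)-\rho\mu V^2 .
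\]
The last two terms are nonpositive, so the solution is global. For $\tau\ge1$ the ODE is autonomous, and $\dif H/\dif\tau<0$ unless $V=0$. On the line $V=0$ we have $\dif V/\dif\tau=1-e^{2\ell}$. LaSalle's invariance principle shows that $(\ell,V)\to(0,0)$, and hence $(\alpha,\ell,V)\to\xi_*$.

The noise acts on every component of $\alpha$. Therefore this path solves \eqref{norm} with the $\tilde\beta_j$ replaced by suitable smooth functions vanishing at $0$. The noise is additive and the drift is locally Lipschitz, so on any finite interval the solution depends continuously on the driving path in the uniform norm. Since Wiener measure charges every ball, the lemma follows.
\end{proof}

Fix $T>0$. By Lemma~\ref{l:access}, the point $\xi_*$ belongs to the support of every invariant probability measure of $P_T$. If there were two such measures, there would be two mutually singular ones, say $\pi_1$ and $\pi_2$. Choose a Borel set $G$ with $\pi_1(G)=1$ and $\pi_2(G)=0$. The continuous function $P_T\mathbf 1_G$ equals $1$ on the support of $\pi_1$ and $0$ on the support of $\pi_2$. This is impossible at $\xi_*$. Parts (2) and (3) are proved.

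\subsection{Time averages}
Let $g(\xi)$ be the probability that the convergence in part (4) holds for the solution starting at $\xi$. By (P3) and Birkhoff's theorem, $g=1$ $\pi$-almost everywhere. The event in question is shift invariant, so $P_\tau g=g$. In particular $g$ is continuous. By \eqref{average} and uniqueness, $T^{-1}\int_0^TP_\tau(\xi,\cdot)\dif\tau$ converges weakly to $\pi$ for every $\xi$. Hence
\[
g(\xi)=\lim_{T\to\infty}\frac1T\int_0^TP_\tau g(\xi)\dif\tau=\int_{\cX}g\,\dif\pi=1 .
\]
This completes the proof of Proposition~\ref{p:main}.\qed

\section{The inviscid limit and the stochastic Euler equations}\label{s:euler}

Proposition~\ref{p:main} allows $\rho=\delta_j=0$. We can therefore identify the vanishing viscosity limit without passing to a subsequence.

\begin{proof}[Proof of Theorem~\ref{t:3}]
Since $\kappa\nu\gamma_k^2\to0$, the solution $u^{\nu,k}$ exists for all small $\nu$. Write
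\[
u^{\nu,k}=a^\nu X+b^\nu Y+U^\nu Z,\qquad r^\nu=\|b^\nu\|,\qquad\zeta^\nu=(a^\nu,\log r^\nu,U^\nu).
\]
The parameters $m$ and $\mu$ in \eqref{par} converge to positive limits. By \eqref{moments}, the laws of $\zeta^\nu(0)$ are therefore tight on $\cX$.

The drift of $\zeta^\nu$ converges in $C^1_{\mathrm{loc}}(\cX)$ to that of the system
\begin{equation}\label{limit}
\begin{aligned}
\dif a&=-U(a'+a)\dif t+\sum_{j\in J}\sigma_je_j\,\dif\beta_j,\\
\dif\log r&=(U-\gamma)\dif t,\qquad \dif U=\big(\|a\|^2-r^2\big)\dif t ,
\end{aligned}
\end{equation}
and the noise does not depend on $\nu$. By Proposition~\ref{p:main} with $\rho=\delta_j=0$, the system \eqref{limit} has global solutions in $\cX$ and exactly one invariant probability measure. Under this measure $a$, $r$ and $U$ have finite moments of all orders.

Suppose that the initial points converge in $\cX$ and that the same Brownian paths are used for all $\nu$. Gronwall's lemma, applied in a compact neighborhood of the limiting trajectory, shows that the solutions converge almost surely, locally uniformly in time. It follows that every weak limit of the laws of $\zeta^\nu(0)$ is invariant for \eqref{limit}. By uniqueness, these laws converge. Applying the same continuity on each interval $[-T,T]$, we conclude that $(\zeta^\nu,W)$ converges in law to the two-sided stationary solution of \eqref{limit} with its driving noise. This solution is ergodic by (P3).

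Set $v=aX+UZ$. Since $\cL(b^\nu Y)=(1+k^2)b^\nu Y$ and $k\to\infty$,
\[
\sup_{|t|\le T}\|b^\nu(t)Y\|_{H^{-1}}\le k^{-1}\sup_{|t|\le T}r^\nu(t)\longrightarrow0\quad\text{in probability}.
\]
Hence $u^{\nu,k}\to v$ in law in $C(\R;H^{-1})$.

By Lemma~\ref{l:geo}, $\Div(Y\otimes Y)=\nabla_YY=Z$. Thus \eqref{formulas} and \eqref{limit} give \eqref{euler}, with $P'=a^2-\|a\|^2$. It\^o's formula for $\|a\|^2+U^2+r^2$ gives the first identity in \eqref{eulerenergy}, and taking expectations gives the second. Finally, \eqref{diss} shows that $\nu\la\cL u^{\nu,k},u^{\nu,k}\ra$ converges in law to $\gamma r^2$.
\end{proof}

\appendix
\section{The geometry of Sol manifolds}\label{s:geo}

Let the matrix of Section~\ref{s:main} act on $\R^2$, and choose linear coordinates in which it is $(x,y)\mapsto(e^{-L}x,e^Ly)$. In these coordinates $\Z^2$ becomes a lattice preserved by this map. The manifold $M$ is the quotient of $\R^3$ by the group generated by the translations of $(x,y)$ along this lattice and by
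\[
(x,y,z)\mapsto(e^{-L}x,e^Ly,z+L).
\]
The group acts freely, properly and cocompactly, and it preserves the metric and the frame in \eqref{metric}. The volume form is a constant multiple of $\dif x\,\dif y\,\dif z$.

\begin{lemma}\label{l:geo}
The only nonzero covariant derivatives among the frame fields are
\begin{equation}\label{conn}
\nabla_XX=-Z,\qquad\nabla_XZ=X,\qquad\nabla_YY=Z,\qquad\nabla_YZ=-Y .
\end{equation}
Every smooth layered field $u$ is divergence-free, satisfies \eqref{formulas}, and obeys
\[
\la\cL u,u\ra=\|\nabla u\|_{L^2}^2+2\theta U^2 .
\]
\end{lemma}

\begin{proof}
The brackets are $[X,Z]=X$, $[Y,Z]=-Y$ and $[X,Y]=0$. The connection defined by \eqref{conn} is torsion-free and compatible with the metric, so it is the Levi-Civita connection. The first formula in \eqref{formulas} follows directly. The form of the volume element shows that $\Div u=0$.

Since $\nabla_XX+\nabla_YY+\nabla_ZZ=0$, we have $\Delta=\nabla_X\nabla_X+\nabla_Y\nabla_Y+\nabla_Z\nabla_Z$. For $f=f(z)$ this gives
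\[
\Delta(fX)=(f''-f)X,\qquad\Delta(fY)=(f''-f)Y,\qquad\Delta Z=-2Z .
\]
By \eqref{conn}, the planes spanned by $(X,Y)$, $(X,Z)$ and $(Y,Z)$ have sectional curvatures $1$, $-1$ and $-1$. The reflections $x\mapsto-x$ and $y\mapsto-y$ are isometries of the universal cover, so the Ricci tensor is diagonal in the frame. Hence $\Ric X=\Ric Y=0$ and $\Ric Z=-2Z$. This proves the second formula in \eqref{formulas}. The last identity follows by integration by parts.
\end{proof}

\begin{thebibliography}{BCCDS24}

\bibitem[AZRS81]{AZRS81} V.~I. Arnold, Ya.~B. Zeldovich, A.~A. Ruzmaikin, D.~D. Sokolov, A magnetic field in a stationary flow with stretching in Riemannian space, \emph{Sov. Phys. JETP} 54 (1981), 1083--1086.

\bibitem[BBP22]{BBP22} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Lagrangian chaos and scalar advection in stochastic fluid mechanics, \emph{J. Eur. Math. Soc.} 24 (2022), 1893--1990.

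\bibitem[BBP25]{BBP25} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, Non-uniqueness of stationary measures for stochastic systems with almost surely invariant manifolds, arXiv:2505.22903.

\bibitem[BCPW19]{BCPW19} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, A sufficient condition for the Kolmogorov 4/5 law for stationary martingale solutions to the 3D Navier--Stokes equations, \emph{Comm. Math. Phys.} 367 (2019), 1045--1075.

\bibitem[BL24]{BL24} J. Bedrossian, K. Liss, Stationary measures for stochastic differential equations with degenerate damping, \emph{Probab. Theory Related Fields} 189 (2024), 101--178.

\bibitem[Ben18]{Ben18} M. Bena\"im, Stochastic persistence, arXiv:1806.08450.

\bibitem[BCCDS24]{BCCDS24} E. Bru\`e, M. Colombo, G. Crippa, C. De Lellis, M. Sorella, Onsager critical solutions of the forced Navier--Stokes equations, \emph{Commun. Pure Appl. Anal.} 23 (2024).

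\bibitem[BD23]{BD23} E. Bru\`e, C. De Lellis, Anomalous dissipation for the forced 3D Navier--Stokes equations, \emph{Comm. Math. Phys.} 400 (2023), 1507--1533.

\bibitem[CCD17]{CCD17} C.~H. Chan, M. Czubak, M.~M. Disconzi, The formulation of the Navier--Stokes equations on Riemannian manifolds, \emph{J. Geom. Phys.} 121 (2017), 335--346.

\bibitem[Che23]{Che23} A. Cheskidov, Dissipation anomaly and anomalous dissipation in incompressible fluid flows, arXiv:2311.04182.

\bibitem[CP25]{CP25} A. Cheskidov, Q. Peng, Anomalous dissipation at Onsager-critical regularity, arXiv:2512.24568.

\bibitem[CH21]{CH21} M. Coti Zelati, M. Hairer, A noise-induced transition in the Lorenz system, \emph{Comm. Math. Phys.} 383 (2021), 2243--2274.

\bibitem[DZ96]{DZ96} G. Da Prato, J. Zabczyk, \emph{Ergodicity for Infinite Dimensional Systems}, Cambridge University Press, 1996.

\bibitem[EKMS00]{EKMS00} W. E, K. Khanin, A. Mazel, Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, \emph{Ann. of Math.} 151 (2000), 877--960.

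\bibitem[FG95]{FG95} F. Flandoli, D. Gatarek, Martingale and stationary solutions for stochastic Navier--Stokes equations, \emph{Probab. Theory Related Fields} 102 (1995), 367--391.

\bibitem[FGH21]{FGH21} J. F\"oldes, N.~E. Glatt-Holtz, D.~P. Herzog, Sensitivity of steady states in a degenerately-damped stochastic Lorenz system, arXiv:2009.08429.

\bibitem[FGV16]{FGV16} S. Friedlander, N. Glatt-Holtz, V. Vicol, Inviscid limits for a stochastically forced shell model of turbulent flow, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 52 (2016), 1217--1247.

\bibitem[Fri95]{Fri95} U. Frisch, \emph{Turbulence: The Legacy of A.~N. Kolmogorov}, Cambridge University Press, 1995.

\bibitem[HPZZ23]{HPZZ23} M. Hofmanov\'a, U. Pappalettera, R. Zhu, X. Zhu, Kolmogorov 4/5 law for the forced 3D Navier--Stokes equations, arXiv:2304.14470.

\bibitem[HZZ22a]{HZZ22a} M. Hofmanov\'a, R. Zhu, X. Zhu, On ill- and well-posedness of dissipative martingale solutions to stochastic 3D Euler equations, \emph{Comm. Pure Appl. Math.} 75 (2022), 2446--2510.

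\bibitem[HZZ22b]{HZZ22b} M. Hofmanov\'a, R. Zhu, X. Zhu, Non-unique ergodicity for deterministic and stochastic 3D Navier--Stokes and Euler equations, arXiv:2208.08290.

\bibitem[IK74]{IK74} K. Ichihara, H. Kunita, A classification of the second order degenerate elliptic operators and its probabilistic characterization, \emph{Z. Wahrsch. Verw. Gebiete} 30 (1974), 235--254.

\bibitem[Kha12]{Kha12} R. Khasminskii, \emph{Stochastic Stability of Differential Equations}, 2nd ed., Springer, 2012.

\bibitem[KK24]{KK24} K. Kinra, U. Koley, Non-uniqueness of H\"older continuous solutions for stochastic Euler and hypodissipative Navier--Stokes equations, arXiv:2407.20270.

\bibitem[LLZ25]{LLZ25} H. L\"u, L. L\"u, R. Zhu, A proof of Onsager's conjecture for the stochastic 3D Euler equations, arXiv:2505.06915.

\bibitem[LZ24]{LZ24} L. L\"u, R. Zhu, Stationary solutions to stochastic 3D Euler equations in H\"older space, arXiv:2401.09894.

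\bibitem[MP14]{MP14} J.~C. Mattingly, \'E. Pardoux, Invariant measure selection by noise: an example, arXiv:1403.3593.

\bibitem[PT25]{PT25} U. Pappalettera, F. Triggiano, Dissipative solutions to randomly forced 3D Euler equations, arXiv:2511.21616.

\bibitem[Vil09]{Vil09} C. Villani, Hypocoercivity, \emph{Mem. Amer. Math. Soc.} 202 (2009), no.~950.

\end{thebibliography}

\end{document}
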